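# Fundamental groups and goodness of the $p$-completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the groups $\pi$ for which every connected space with fundamental group $\pi$ is $p$-good in the sense of Bousfield and Kan: they are exactly the groups with finite pro-$p$ completion. We also show that a $p$-good finite $2$-complex with infinite pro-$p$ fundamental group has an aspherical $p$-completion. This reduces the classification of $p$-good finite $2$-complexes to a question of Mislin on pro-$p$ groups, and completes it when the pro-$p$ fundamental group is $p$-adic analytic.

## 1 Introduction

This paper concerns the problem of deciding when $p$-completion preserves mod $p$ homology. Write $\widehat X$ for the Bousfield–Kan completion of a connected space $X$ at a prime $p$. The space $X$ is called *$p$-good* if $X\to\widehat X$ is a mod $p$ homology isomorphism, and *$p$-bad* otherwise. The difficulty is that $\widehat X$ is an inverse limit, whose homology can be much larger than that of the tower defining it.

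Bousfield and Kan proved that nilpotent spaces are $p$-good. They also found two conditions on the fundamental group alone that guarantee goodness: that it is finite, or that it has no quotient of order $p$ [BK, Ch. VII]. Bousfield [B] enlarged the class of known good spaces and gave the first bad finite complexes, the wedges $S^1\vee S^n$. Ivanov and Mikhailov [IM] later showed that for $S^1\vee S^1$ the failure occurs in degree $2$.

Our first result determines how far a condition on the fundamental group alone can go. It has no finiteness hypothesis.

**Theorem A.** *For a group $\pi$, the following are equivalent.*

1. *Every connected space with fundamental group $\pi$ is $p$-good.*
2. *The pro-$p$ completion of $\pi$ is finite.*

*If the pro-$p$ completion of $\pi$ is infinite, then $Y\vee S^n$ is $p$-bad for every connected space $Y$ with fundamental group $\pi$ and every $n\geq 2$.*

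We then turn to the classification of $p$-good finite complexes, in dimension two. Write $G$ for the pro-$p$ completion of $\pi_1X$. Mislin asked for which pro-$p$ groups the comparison maps
$$H^q_{\mathrm{cont}}(G;\mathbb F_p)\longrightarrow H^q_{\mathrm{disc}}(G;\mathbb F_p)\tag{1}$$
are isomorphisms [FKRS, Question 1].

**Theorem B.** *Let $X$ be a connected finite $2$-complex.*

(a) *The complex $X$ is $p$-good if and only if either $G$ is finite, or $\widehat X\simeq K(G,1)$ and all the maps (1) are isomorphisms.*

(b) *If $G$ is $p$-adic analytic, then $X$ is $p$-good if and only if $G$ is finite or $\chi(X)=0$.*

Both theorems rest on one construction of homology classes. For complexes of finite type it gives the following criterion, in which $\mathbb F_p[[G]]$ is the completed group algebra.

**Theorem C.** *Let $X$ be a connected CW complex of finite type with $G$ infinite, and let $n\geq2$. Suppose that some class in $H^n(X;\mathbb F_p[[G]])$ evaluates non-trivially on $\pi_n\widehat X$. Then $H_{2n}(\widehat X;\mathbb F_p)$ is uncountable.*

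The idea of locating the extra homology in the difference between an algebraic and a completed tensor square comes from [B] and [IM], which work with power series in one variable. A general pro-$p$ group need not map onto $\mathbb Z_p$, and its discrete homology is mostly unknown. We therefore build cycles directly from relations between Whitehead products. We detect them by a counting argument that works for every infinite finitely generated pro-$p$ group.

These results do not classify the $p$-good finite complexes of all dimensions. In dimension two, they leave open exactly the case where $\widehat X$ is aspherical and $G$ is not analytic, which is a case of Mislin's question.

**Overview of the paper.** Section 2 collects the facts about completions that we need. Section 3 contains the counting argument. In Section 4 we construct the cycles and prove Theorem C. Section 5 proves Theorem A and classifies the good wedges of finite type. Section 6 proves Theorem B and gives a consequence for $4$-manifolds.

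## 2 Preliminaries

Homology and cohomology are singular, with coefficients in $\mathbb F_p$ unless others are indicated. Unadorned tensor products are taken over $\mathbb F_p$ and are never completed. A pro-$p$ group is called finitely generated if it is so topologically.

### 2.1 Pro-$p$ spaces

By a *pro-$p$ space* we mean the homotopy limit $Z=\operatorname{holim}_sY_s$ of a given tower of pointed connected spaces, each having finitely many non-trivial homotopy groups, all of them finite $p$-groups. We regard $Z$ as an ordinary space.

The groups $\pi_nZ=\lim_s\pi_nY_s$ are pro-$p$ groups. By naturality, the action of $G=\pi_1Z$ and the Whitehead products are continuous. In particular, $\pi_nZ$ is a module over $\mathbb Z_p[[G]]$ for $n\geq2$.

Replacing $Y_s$ by the cover corresponding to the image of $G$ gives a pro-isomorphic tower, so we may assume that each $G\to\pi_1Y_s$ is onto. The cover of $Z$ corresponding to an open subgroup of $G$ is again a pro-$p$ space.

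### 2.2 The $p$-completion

Recall that $\widehat X$ is the limit of a natural tower $\{R_sX\}$ of nilpotent spaces, where $R=\mathbb F_p$. We use the following facts from [BK, Chs. III, IV and VII].

* If $E$ is built by finitely many principal fibrations from Eilenberg–Mac Lane spaces of $\mathbb F_p$-vector spaces, then $\pi_*E\to\{\pi_*R_sE\}$ is a pro-isomorphism. In particular, $E\simeq\widehat E$.
* If $H_1(X)=0$, then $X$ is $p$-good.
* If $X$ is of finite type, then $\widehat X=\operatorname{holim}_sY_s$ is naturally a pro-$p$ space. Its fundamental group is the pro-$p$ completion $G$ of $\pi_1X$, and $\operatorname{colim}_sH^*(Y_s)\cong H^*(X)$.

**Lemma 2.1.** *Let $X'\to X$ be a connected regular cover whose deck group $Q$ is a finite $p$-group. Then $X$ is $p$-good if and only if $X'$ is.*

*Proof.* The group $Q$ acts nilpotently on every $\mathbb F_p[Q]$-module. By the fibre lemma [BK, II.5.1] applied to $X'\to X\to BQ$, the completion of $X'$ is the corresponding $Q$-cover of $\widehat X$. If $X'$ is good, comparison of Serre spectral sequences shows that $X$ is good. Conversely, the homology of each cover is the homology of its base with coefficients in $\mathbb F_p[Q]$. This module has a finite filtration with trivial quotients, so the five lemma applies. ∎

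### 2.3 Coefficients in the completed group algebra

Let $Z$ be a pointed connected space and $M$ a $\pi_1Z$-module. For $n\geq2$, a class $\iota\in H^n(Z;M)$ defines an equivariant homomorphism
$$h_\iota\colon\pi_nZ\longrightarrow M,\qquad a\longmapsto a^*\iota\in H^n(S^n;M)=M.$$

Now let $X$ be of finite type and put $\Lambda=\mathbb F_p[[G]]$. The cellular complex $C_*(X;\Lambda)$ consists of finitely generated free left $\Lambda$-modules. By induction on the length of the module, the isomorphism $\operatorname{colim}_sH^*(Y_s)\cong H^*(X)$ extends to coefficients in any finite $\Lambda$-module. Dualizing and passing to the limit gives
$$H_n(X;\Lambda)\cong\lim_sH_n(\widetilde Y_s),$$
where $\widetilde Y_s$ is the universal cover. Thus $H_1(X;\Lambda)=0$, and there are Hurewicz maps $\pi_n\widehat X\to H_n(X;\Lambda)$ for $n\geq2$. The Hurewicz theorem for pro-spaces [AM, §4] gives the following.

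**Lemma 2.2.** *Let $n\geq2$. If $H_i(X;\Lambda)=0$ for $2\leq i<n$, then $\pi_i\widehat X=0$ in this range and $\pi_n\widehat X/p\cong H_n(X;\Lambda)$.*

The evaluation in Theorem C is the composite
$$\pi_n\widehat X\longrightarrow H_n(X;\Lambda)\xrightarrow{\ \langle\iota,-\rangle\ }\Lambda .\tag{2}$$

**Lemma 2.3.** *For every $\iota\in H^n(X;\Lambda)$ with $n\geq 2$, there is a class $\hat\iota\in H^n(\widehat X;\Lambda)$ such that $h_{\hat\iota}$ is the continuous homomorphism (2).*

*Proof.* For an open normal subgroup $U\subseteq G$, the reduction of $\iota$ determines an element of $\operatorname{colim}_sH^n(Y_s;\mathbb F_p[G/U])$, and hence of $H^n(\widehat X;\mathbb F_p[G/U])$. These elements are compatible. Along a cofinal sequence of subgroups $U$, the singular cochain complexes of $\widehat X$ with these coefficients form a tower of surjections with limit $C^*(\widehat X;\Lambda)$. The compatible family therefore lifts to a class $\hat\iota$. Modulo each $U$, both $h_{\hat\iota}$ and (2) are given by evaluating the same class on some $Y_s$. ∎

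## 3 The tensor square of a completed group algebra

Throughout this section, $H$ is an infinite finitely generated pro-$p$ group and $\Lambda=\mathbb F_p[[H]]$. Let $\beta\mapsto\beta^*$ be the continuous anti-involution with $g^*=g^{-1}$ for $g\in H$. Let
$$T(H)=(\Lambda\otimes\Lambda)_H$$
be the quotient of the algebraic tensor square by the span of the elements $gu\otimes gv-u\otimes v$. No closure is taken.

**Proposition 3.1.** *For $\varepsilon=\pm1$, the homomorphism*
$$\theta\colon\Lambda\to T(H),\qquad \theta(\beta)=[\,\beta\otimes1-1\otimes\beta^*+\varepsilon\,(1\otimes\beta-\beta^*\otimes1)\,]$$
*has uncountable image.*

Note that $\theta$ vanishes on the dense subring $\mathbb F_p[H]$. To bound its kernel, let $K_r$ be the set of those $\beta$ for which there is an identity
$$\beta\otimes1-1\otimes\beta^*+\varepsilon\,(1\otimes\beta-\beta^*\otimes1)=\sum_{j=1}^r\,(g_ju_j\otimes g_jv_j-u_j\otimes v_j)\tag{3}$$
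with $g_j\in H$ and $u_j,v_j\in\Lambda$. Then $\ker\theta=\bigcup_rK_r$. Put
$$\mu(\beta)=\beta^*-\varepsilon\beta .$$
The next lemma is a counting version of the zigzag argument from the theory of ring epimorphisms, cf. [S].

**Lemma 3.2.** *There is a constant $c_r$ such that, for every finite continuous quotient $Q$ of $H$, the image of $\mu(K_r)$ in $\mathbb F_p[Q]$ has at most $c_r|Q|^r$ elements.*

*Proof.* For each $\beta\in K_r$, choose an identity (3) and reduce it to $V\otimes V$, where $V=\mathbb F_p[Q]$. Define the *type* of $\beta$ to consist of the images of $g_1,\dots,g_r$ in $Q$, together with the space of linear relations in $V$ among the list of vectors
$$1,\ \beta,\ \beta^*,\ u_1,\dots,u_r,\ g_1u_1,\dots,g_ru_r .$$
There are at most $c_r|Q|^r$ types, where $c_r$ is the number of subspaces of $\mathbb F_p^{2r+3}$. We claim that the type determines the image of $\mu(\beta)$ in $V$.

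Suppose that $\beta$ and $\beta'$ have the same type. Then some linear map $L\colon V\to V$ carries the list for $\beta$, term by term, to the list for $\beta'$. Applying $L\otimes\mathrm{id}$ to the identity for $\beta$ gives
$$\beta'\otimes1-1\otimes\beta^*+\varepsilon\,(1\otimes\beta-\beta'^*\otimes1)=\sum_{j=1}^r\,(g_ju'_j\otimes g_jv_j-u'_j\otimes v_j).$$
Now apply the linear map $V\otimes V\to V$ given by $u\otimes v\mapsto u^*v$. The right-hand side goes to zero, since $(gu)^*(gv)=u^*v$. The left-hand side goes to
$$\beta'^*-\beta^*+\varepsilon\beta-\varepsilon\beta'=\mu(\beta')-\mu(\beta).$$
This proves the claim. ∎

*Proof of Proposition 3.1.* A finitely generated profinite group of exponent $2$ is finite. Hence there are $g_0\in H$ and an open normal subgroup $U_0$ with $g_0^2\notin U_0$. Put $\delta=1/(2[H:U_0])$.

Let $U\subseteq U_0$ be open and normal in $H$, and let $Q=H/U$. No element of the coset $g_0U_0/U$ equals its inverse. The vectors $\mu(g)=g^{-1}-\varepsilon g$, taken once for each two-element set $\{g,g^{-1}\}\subseteq Q$, are non-zero and have disjoint supports. Therefore
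$$|\mu(\mathbb F_p[Q])|\geq p^{\delta|Q|}.$$

Consider the compact group $P=\mu(\Lambda)$ with its normalized Haar measure. Its image in $\mathbb F_p[Q]$ is $\mu(\mathbb F_p[Q])$. By Lemma 3.2, the set $\mu(K_r)$ lies in an open and closed subset of $P$ of measure at most $c_r|Q|^rp^{-\delta|Q|}$. As $H$ is infinite, $|Q|$ can be taken arbitrarily large, so $\mu(K_r)$ is a null set.

If the image of $\theta$ were countable, then $\Lambda$ would be a countable union of translates of the sets $K_r$. Applying $\mu$ would express $P$ as a countable union of null sets, which is impossible. ∎

## 4 Cycles from Whitehead products

Let $Z$ be a pointed connected space with fundamental group $G$, let $M$ be an $\mathbb F_p[G]$-module, and let $\iota\in H^n(Z;M)$ with $n\geq2$. Evaluating the cup square of $\iota$ defines a homomorphism
$$\sigma_\iota\colon H_{2n}(Z)\longrightarrow(M\otimes M)_G .$$
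Theorems A and C will both follow from the next proposition.

**Proposition 4.1.** *Let $Z$ be a pro-$p$ space whose fundamental group $G$ is finitely generated, and let $H$ be an infinite continuous quotient of $G$. Let $n\geq2$ and $\iota\in H^n(Z;\mathbb F_p[[H]])$. If $h_\iota$ is continuous and has $1$ in its image, then $\sigma_\iota\colon H_{2n}(Z)\to T(H)$ has uncountable image.*

*Proof of Theorem C, assuming Proposition 4.1.* By Lemma 2.3, there are $\iota\in H^n(\widehat X;\mathbb F_p[[G]])$ with $h_\iota$ continuous and $a\in\pi_n\widehat X$ with $x=h_\iota(a)\neq0$. Choose an open normal subgroup $U$ such that $x$ has non-zero image in $\mathbb F_p[G/U]$. Write
$$x=\sum_tx_t\,t,\qquad x_t\in\mathbb F_p[[U]],$$
where $t$ runs over coset representatives. Some $x_t$ has non-zero augmentation, and so is a unit of the local ring $\mathbb F_p[[U]]$. For this $t$, the map $y\mapsto y_tx_t^{-1}$ is a continuous $U$-linear map $\mathbb F_p[[G]]\to\mathbb F_p[[U]]$ sending $x$ to $1$.

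Let $Z$ be the cover of $\widehat X$ corresponding to $U$. Pull $\iota$ back to $Z$ and change coefficients along this map. Since $U$ is infinite and finitely generated, Proposition 4.1 shows that
$$H_{2n}(Z)=H_{2n}(\widehat X;\mathbb F_p[G/U])$$
is uncountable. The module $\mathbb F_p[G/U]$ has a finite filtration with quotients $\mathbb F_p$, so $H_{2n}(\widehat X)$ is uncountable too. ∎

For the proposition we need two lemmas. The first holds for any pointed connected space $Z$.

**Lemma 4.2.** *Let $a_i,b_i\in\pi_nZ$, $\gamma_j\in\pi_{2n-1}Z$ and $g_j\in G$ be finitely many elements satisfying*
$$\sum_i[a_i,b_i]=\sum_j(g_j\gamma_j-\gamma_j).\tag{4}$$
*Then the image of $\sigma_\iota$ contains the class of*
$$\sum_i\big(h_\iota(a_i)\otimes h_\iota(b_i)+(-1)^n\,h_\iota(b_i)\otimes h_\iota(a_i)\big).$$

*Proof.* Take a wedge with a circle for each $g_j$, an $n$-sphere for each $a_i$ and each $b_i$, and a $(2n-1)$-sphere for each $\gamma_j$. Attach a $2n$-cell along the difference of the two sides of (4), and call the result $\Sigma$. By (4), the given elements define a map $f\colon\Sigma\to Z$. The attaching map has trivial Hurewicz image, so the top cell defines a class $e\in H_{2n}(\Sigma)$.

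Collapsing the $(2n-1)$-spheres gives a map
$$q\colon\Sigma\longrightarrow\Sigma'=\Big(\bigvee_jS^1\Big)\vee\Sigma'',$$
where $\Sigma''$ consists of the $n$-spheres with a cell attached along $\sum_i[a_i,b_i]$. The map $q$ is an isomorphism on fundamental groups. It is also an isomorphism on $H^n(-;M)$: all cells below dimension $2n$ are attached trivially, so both groups are a sum of copies of $M$ indexed by the $n$-spheres.

Thus $f^*\iota=q^*\iota'$ for some class $\iota'$, and $\sigma_\iota(f_*e)$ is the value of $\iota'\cup\iota'$ on the top class of $\Sigma''$. On this simply connected complex,
$$\iota'=\sum_i\big(x_i\otimes h_\iota(a_i)+y_i\otimes h_\iota(b_i)\big),$$
where $x_i,y_i$ are dual to the $n$-spheres. Up to a common sign, each $x_iy_i=(-1)^ny_ix_i$ is dual to the top cell, and all other products of these classes vanish. This gives the stated class, up to sign. ∎

The second lemma supplies relations of the form (4).

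**Lemma 4.3.** *Let $Z$ be a pro-$p$ space and let $g_1,\dots,g_d$ generate $G=\pi_1Z$ topologically. For all $a,b\in\pi_nZ$ and $\beta\in\mathbb Z_p[[G]]$,*
$$[\beta a,b]-[a,\beta^*b]\ \in\ N:=\sum_{j=1}^d(g_j-1)\,\pi_{2n-1}Z .$$

*Proof.* The subgroup $N$ is a continuous image of the compact group $(\pi_{2n-1}Z)^d$, so it is closed. Each $g_j^{\pm1}$ preserves $N$ and acts trivially on the quotient. By continuity, the same holds for every $g\in G$. Hence
$$[ga,b]=g\,[a,g^{-1}b]\equiv[a,g^{-1}b]\pmod N .$$
By additivity the assertion holds for $\beta\in\mathbb Z[G]$. This ring is dense in $\mathbb Z_p[[G]]$, the expression is continuous in $\beta$, and $N$ is closed. ∎

*Proof of Proposition 4.1.* Choose $a\in\pi_nZ$ with $h_\iota(a)=1$. Let $\beta\in\mathbb Z_p[[G]]$ have image $\bar\beta$ in $\mathbb F_p[[H]]$. As $h_\iota$ is continuous and equivariant, $h_\iota(\beta a)=\bar\beta$ and $h_\iota(\beta^*a)=\bar\beta^*$.

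By Lemma 4.3, the element $[\beta a,a]+[a,-\beta^*a]$ satisfies a relation of the form (4). By Lemma 4.2, the image of $\sigma_\iota$ contains $\theta(\bar\beta)$, with $\varepsilon=(-1)^n$. Every element of $\mathbb F_p[[H]]$ is of the form $\bar\beta$, so Proposition 3.1 completes the proof. ∎

## 5 Fundamental groups that force goodness

### 5.1 Proof of Theorem A

Let $G$ be the pro-$p$ completion of $\pi$.

Suppose first that $G$ is finite, and let $\pi'$ be the kernel of $\pi\to G$. If $\pi'$ had a normal subgroup of index $p$, the intersection of its finitely many conjugates would be a normal subgroup of $p$-power index in $\pi$, properly contained in $\pi'$. This is impossible, so $H_1(\pi')=0$. For any $X$ with fundamental group $\pi$, the cover corresponding to $\pi'$ is therefore $p$-good. By Lemma 2.1, so is $X$.

Now suppose that $G$ is infinite, and let $X=Y\vee S^n$. Since $X$ need not be of finite type, we construct a class on $\widehat X$ directly. Put $V=H_1(\pi)$, and define towers of groups $Q_s$ and modules $M_s$ as follows.

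* If $V$ is finite, then $G$ is finitely generated. Let $Q_s$ run through a cofinal sequence of its finite continuous quotients, and let $M_s=\mathbb F_p[Q_s]$.
* If $V$ is infinite, let $Q_s=V$ and $M_s=\mathbb F_p[V]/I^s$, where $I$ is the augmentation ideal.

Put $H=\lim Q_s$ and $M=\lim M_s$. Regarding all groups as discrete, form the Borel constructions
$$E=K(M,n)_{hH},\qquad E_s=K(M_s,n)_{hQ_s}.$$
Both towers are surjective, so $E\simeq\operatorname{holim}_sE_s$. Each $E_s$ is of the kind considered in the first item of Section 2.2.

Let $f\colon X\to E$ be given by $Y\to BH\to E$ and by $1\in M=\pi_nE$. It extends over the completion as
$$\widehat X\longrightarrow\operatorname{holim}_s\widehat E_s\simeq E .$$
Pulling back the tautological class gives $\iota\in H^n(\widehat X;M)$. This class vanishes on $Y$ and takes the value $1$ on $S^n$.

**The case where $V$ is finite.** Here $H=G$ and $M=\mathbb F_p[[G]]$. Choose a finite wedge of circles $W$ and a map $W\to Y$ that is onto on $H_1$. Put $K=W\vee S^n$.

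The composites $\widehat K\to\widehat E_s$ are completions of maps between spaces of finite type, so they are continuous on homotopy groups. Hence $\pi_1\widehat K\to G$ is a continuous surjection, and the pullback of $\iota$ to $\widehat K$ satisfies the hypotheses of Proposition 4.1. It follows that $\sigma_\iota$ has uncountable image on $H_{2n}(\widehat X)$. But $\sigma_\iota$ vanishes on the image of $H_{2n}(X)=H_{2n}(Y)$. Thus $X$ is $p$-bad.

**The case where $V$ is infinite.** Here the failure occurs in degree $n$. Choose $g_1,g_2,\ldots\in\pi$ whose images form part of a basis of $V$. Partition the indices into blocks $B_1,B_2,\dots$ with $|B_k|=k$, and put
$$\beta_k=\prod_{i\in B_k}(g_i-1)\in\mathbb Z[\pi].$$
Let $u\in\pi_nX$ be the class of the sphere. Since $R_sX$ is nilpotent, $\beta_ku$ vanishes in $\pi_nR_sX$ for large $k$. So $\sum_k\beta_ku$ defines an element of $\lim_s\pi_nR_sX$, which lifts to some $a\in\pi_n\widehat X$. By naturality and the pro-isomorphisms of Section 2.2,
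$$h_\iota(a)=\beta:=\sum_k\beta_k\in M .$$

Evaluation of $\iota$ gives a map $H_n(\widehat X)\to M_V$. It sends the Hurewicz image of $a$ to $[\beta]$, and it sends the image of $H_n(X)$ into $\mathbb F_p\cdot[1]$. It remains to show that $[\beta]\notin\mathbb F_p\cdot[1]$.

Otherwise $\beta\in\mathbb F_p+\sum_{v\in F}(v-1)M$ for some finite set $F\subseteq V$. Choose $k$ such that no element of $F$ involves a basis vector indexed by $B_k$. Project $V$ onto the span $V_k$ of these basis vectors, killing the other basis vectors. The augmentation ideal of $\mathbb F_p[V_k]$ is nilpotent, so this projection induces a ring map $M\to\mathbb F_p[V_k]$. It kills $v-1$ for $v\in F$ and sends $\beta$ to $\beta_k$. But $\beta_k$ is a non-zero element of the augmentation ideal of $\mathbb F_p[V_k]$, and so is not a scalar. This contradiction shows that $X$ is $p$-bad. ∎

### 5.2 Wedges

Theorem C also extends Bousfield's examples to a classification of the good wedges of finite type. Call a space *acyclic* if its reduced mod $p$ homology vanishes.

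**Proposition 5.1.** *Let $X$ and $Y$ be connected complexes of finite type, neither of them acyclic. Then $X\vee Y$ is $p$-good if and only if its pro-$p$ fundamental group $G$ is finite, or $p=2$ and both $X$ and $Y$ have acyclic double covers.*

*Proof.* By Theorem A we may assume that $G$ is infinite. Put $\Lambda=\mathbb F_p[[G]]$.

Suppose first that one summand, say $Y$, has $H^1(Y)=0$. Let $n\geq2$ be minimal with $H_n(Y)\neq0$. The local system $\Lambda$ is trivial on $Y$, so
$$C_*(X\vee Y;\Lambda)=C_*(X;\Lambda)\oplus\big(\Lambda\otimes\widetilde C_*(Y)\big).$$
A non-zero class in $H^n(Y)$ therefore defines a class in $H^n(X\vee Y;\Lambda)$. By Lemma 2.2 applied to $Y$, it is non-zero on the image of $\pi_n\widehat Y$. Theorem C shows that $X\vee Y$ is bad.

Otherwise, choose connected regular covers $X'\to X$ and $Y'\to Y$ of degree $p$. The resulting $(\mathbb Z/p)^2$-cover of $X\vee Y$ is homotopy equivalent to a wedge of $p$ copies of $X'$, $p$ copies of $Y'$ and $(p-1)^2$ circles. Write it as $S^1\vee W$. By Lemma 2.1, it suffices to decide whether this space is good.

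If $H^1(W)\neq0$, a further regular cover of degree $p$ retracts onto $S^1\vee S^1$. That space is bad [B] and retracts of good spaces are good, so $S^1\vee W$ is bad. If $H^1(W)=0$ and $W$ is not acyclic, then $S^1\vee W$ is bad by the first case.

Finally, $W$ is acyclic exactly when $p=2$ and both $X'$ and $Y'$ are acyclic. In that case $S^1\vee W\to S^1$ is a homology isomorphism, so it induces an equivalence of completions, and $S^1\vee W$ is good. ∎

## 6 Complexes of dimension two

### 6.1 Reduction to Mislin's question

*Proof of Theorem B(a).* By Theorem A we may assume that $G$ is infinite. Put $\Lambda=\mathbb F_p[[G]]$. As $X$ has dimension two, $H_2(X;\Lambda)$ is a submodule of the free module $C_2(X;\Lambda)$, and the higher homology vanishes.

Suppose that $H_2(X;\Lambda)\neq0$. Then some coordinate function $C_2(X;\Lambda)\to\Lambda$ is non-zero on it. This function is a cocycle, since there are no $3$-cells. The map $\pi_2\widehat X\to H_2(X;\Lambda)$ is onto by Lemma 2.2. So $\widehat X$ is not aspherical, and Theorem C shows that $H_4(\widehat X)$ is uncountable. Hence $X$ is bad.

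Suppose instead that $H_2(X;\Lambda)=0$. By Lemma 2.2, $\widehat X\simeq K(G,1)$. Moreover, $C_*(X;\Lambda)$ is a free resolution of $\mathbb F_p$ over $\Lambda$, so the composite
$$H^*_{\mathrm{cont}}(G)\longrightarrow H^*_{\mathrm{disc}}(G)=H^*(\widehat X)\longrightarrow H^*(X)$$
is an isomorphism. The second map is therefore an isomorphism if and only if the first is. ∎

The resolution in this proof has length two, which gives the following.

**Corollary 6.1.** *Let $\pi$ be a finitely presented group whose pro-$p$ completion is infinite and has cohomological dimension greater than two. Then every finite $2$-complex with fundamental group $\pi$ is $p$-bad.*

**Example 6.2.** Let $p$ be odd and $m\geq3$, and let $\pi$ be the principal congruence subgroup of level $p$ in $\mathrm{SL}_m(\mathbb Z)$. By the congruence subgroup property [BMS], its pro-$p$ completion is open in $\mathrm{SL}_m(\mathbb Z_p)$. So every finite presentation complex of $\pi$ is $p$-bad, although no open subgroup of the completion maps onto $\mathbb Z_p$.

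### 6.2 Analytic fundamental groups

We use three known results.

* A $p$-adic analytic pro-$p$ group has an open normal uniform subgroup, and the completed group algebra over $\mathbb F_p$ of a uniform group is a noetherian domain [DDMS, Chs. 7 and 8].
* The cohomological dimension of a uniform group equals its dimension [L].
* The maps (1) are isomorphisms for poly-$\mathbb Z_p$ groups. This is due to Mislin; see [FKRS, Theorem 2.10].

*Proof of Theorem B(b).* We may assume that $G$ is infinite. By Lemma 2.1 and the multiplicativity of the Euler characteristic, we may also assume that $G$ is uniform. Then $\Lambda=\mathbb F_p[[G]]$ has a division ring of fractions $D$, which is flat over $\Lambda$.

We have $H_0(X;D)=0$, since $g-1$ is invertible in $D$ for $g\neq1$. We also have $H_1(X;D)=D\otimes_\Lambda H_1(X;\Lambda)=0$. Hence
$$\dim_D\big(D\otimes_\Lambda H_2(X;\Lambda)\big)=\chi(X).$$
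The module $H_2(X;\Lambda)$ is torsion-free, being contained in a free module. So it vanishes exactly when $\chi(X)=0$.

If $\chi(X)\neq0$, the proof of (a) shows that $X$ is bad. If $\chi(X)=0$, then $\widehat X\simeq K(G,1)$ and $G$ is uniform of dimension at most two. Such a group is poly-$\mathbb Z_p$, so $X$ is good by (a) and Mislin's result. ∎

The same rank computation applies to $4$-manifolds.

**Corollary 6.3.** *Let $X$ be a closed connected oriented $4$-manifold with $\chi(X)\neq0$. If $G$ is infinite and $p$-adic analytic, then $X$ is $p$-bad.*

*Proof.* Replace $X$ by a homotopy equivalent finite complex, and assume as above that $G$ is uniform. The homology $H_i(X;D)$ vanishes for $i=0,1$, and by Poincaré duality also for $i=3,4$. So $H_2(X;D)\neq0$, and some $D$-valued $2$-cocycle is non-zero on $H_2(X;\Lambda)$. Multiplying its finitely many values on the right by a common denominator gives a $\Lambda$-valued cocycle with the same property. Lemma 2.2 and Theorem C now apply. ∎

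## References

[AM] M. Artin and B. Mazur, *Etale Homotopy*, Lecture Notes in Math. 100, Springer, 1969.

[B] A. K. Bousfield, On the $p$-adic completions of nonnilpotent spaces, *Trans. Amer. Math. Soc.* 331 (1992), 335–359.

[BK] A. K. Bousfield and D. M. Kan, *Homotopy Limits, Completions and Localizations*, Lecture Notes in Math. 304, Springer, 1972.

[BMS] H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\geq3$) and $\mathrm{Sp}_{2n}$ ($n\geq2$), *Publ. Math. IHÉS* 33 (1967), 59–137.

[DDMS] J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, *Analytic Pro-$p$ Groups*, 2nd ed., Cambridge University Press, 1999.

[FKRS] G. A. Fernández-Alcober, I. V. Kazachkov, V. N. Remeslennikov and P. Symonds, Comparison of the discrete and continuous cohomology groups of a pro-$p$ group, *St. Petersburg Math. J.* 19 (2008), 961–973.

[IM] S. O. Ivanov and R. Mikhailov, On discrete homology of a free pro-$p$-group, *Compos. Math.* 154 (2018), 2195–2204.

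[L] M. Lazard, Groupes analytiques $p$-adiques, *Publ. Math. IHÉS* 26 (1965).

[S] L. Silver, Noncommutative localizations and applications, *J. Algebra* 7 (1967), 44–76.
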